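\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Strong solutions of SBE with weak dissipation]{Strong solutions of stochastic Burgers equations\\ with arbitrarily weak dissipation}
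\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gubinelli and Jara constructed probabilistically weak solutions, with white noise marginals, of the periodic equation
$$
\partial_t u=-A^\theta u+\partial_x u^2+\sqrt2\,A^{\theta/2}\xi
$$
when $\theta>1/2$. We remove this restriction. For every $\theta\le 1/2$ we construct controlled solutions in their sense which are moreover probabilistically strong and Markov, and which solve the martingale problem for the formal generator. These solutions can approximate the diffusion associated with any finite dimensional polynomial drift preserving the white noise, so they are not unique. This approximation property holds if and only if $\theta\le1/2$. Without dissipation and noise, the construction gives deterministic semiflows for the inviscid Burgers equation which preserve the white noise.
\end{abstract}

\maketitle

The fractional stochastic Burgers equation (SBE$_\theta$) on the torus $\TT=(-\pi,\pi]$ reads
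\begin{equation}\label{eq:sbe}
\dd u_t=-\nu A^\theta u_t\,\dd t+\lambda F(u_t)\,\dd t+\sqrt{2\nu}\,A^{\theta/2}\dd W_t,\qquad F(u)=\partial_\xi(u^2).
\end{equation}
Here $A=-\partial_\xi^2$, $\nu\ge0$, $\lambda\neq0$, and $W$ is a cylindrical Brownian motion on the space $H$ of mean zero functions in $L^2(\TT)$. Formally the equation preserves the white noise $\mu$ on $H$, although $F$ is not defined on samples of $\mu$.

Building on the energy solutions of Gon\c calves and Jara~\cite{GoJ}, Gubinelli and Jara~\cite{GJ} introduced \emph{controlled solutions} of~\eqref{eq:sbe}. These are stationary processes with marginal $\mu$ which have a forward and a backward martingale decomposition, and along which the time integral of $F$ makes sense. The main theorem of~\cite{GJ} gives their existence for $\nu>0$ and $\theta>1/2$. The proof is by compactness, so the solutions are probabilistically weak. Pathwise uniqueness is proved there for $\theta>5/4$.

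Later work has mostly concerned uniqueness. Gubinelli and Perkowski proved pathwise uniqueness for $\theta=1$~\cite{GP1} and uniqueness in law for $\theta>3/4$~\cite{GP2}. The framework of Gr\"afner, Perkowski and Popat~\cite{GPP} reaches the scaling critical value $\theta=3/4$. All these results stay inside the range $\theta>1/2$.

The exponent $1/2$ comes from a divergence. Along the Ornstein--Uhlenbeck process, the time integral of the first Fourier mode of $F$, cut off at frequency $N$, has variance of order $\sum_{q<N}(1+q^{2\theta})^{-1}$. This is unbounded when $\theta\le1/2$, and no additive renormalization removes it. In related problems such a blow-up is compensated by sending the coupling constant to zero~\cite{GT,Ha}. Convex integration produces strong solutions of some supercritical SPDEs at fixed coupling~\cite{HZZ}, but it does not give the prescribed marginals and the backward martingale required here. For the inviscid equation on the line, Gr\"afner~\cite{Gr} has recently obtained a weak formulation satisfied by the stationary KPZ fixed point. That evolution is not determined by its initial condition.

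In this paper we prove existence in the whole remaining range $\theta\le1/2$, at fixed coupling (Theorem~\ref{th:existence}). Together with~\cite{GJ}, this shows that controlled solutions exist for every real $\theta$. Our solutions are measurable functions of $u_0$ and $W$, they are Markov, and they satisfy the It\^o formula for the formal generator. They can also be chosen close, mode by mode, to the solution of the equation in which $\lambda F$ is replaced by any finite dimensional polynomial drift preserving $\mu$. Hence uniqueness in law fails even among strong solutions. The range $\theta\le 1/2$ is optimal for this approximation property (Theorem~\ref{th:threshold}). The case $\nu=0$ is included.

The construction makes use of the divergence. Each pair of frequencies $(q,q+k)$ exerts a force on the mode $k$. If the relative phase of the pair turns at a speed $\Delta_q$, the pair contributes an averaged drift of size $1/\Delta_q$ and a fluctuation of variance $q^{2\theta}/\Delta_q^2$. When $\theta\le1/2$ the drifts can add up to a fixed amount while the total fluctuation is as small as we like. We can then replace an artificial drift on a low mode by the Burgers force, at the price of new artificial drifts on higher modes, and iterate.

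This strategy is inspired by convex integration~\cite{DS}, by the generation of Lie brackets through oscillating controls~\cite{SL}, and by the use of mode interactions to control fluid equations~\cite{AS}. The estimates combine perturbed test functions~\cite{PSV} with the It\^o trick of~\cite{GJ}.

We do not claim that these solutions are limits of the unmodified Galerkin scheme, or that their laws are invariant under translations. The method does not decide whether strong solutions exist for $1/2<\theta<3/4$.

\bigskip
\textbf{Plan.} Sec.~\ref{sec:controlled} recalls the notion of solution. Sec.~\ref{sec:drifts} describes the finite dimensional drifts which preserve $\mu$. Sec.~\ref{sec:estimates} contains the main estimate, which is iterated in Sec.~\ref{sec:approx}. In Sec.~\ref{sec:existence} we identify the drift of the limit and prove existence. Sec.~\ref{sec:nonuniq} deals with non-uniqueness and Sec.~\ref{sec:inviscid} with the inviscid equation.

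\bigskip
\textbf{Notations.} We use the real basis $f_{2k-1}=\pi^{-1/2}\cos k\xi$, $f_{2k}=\pi^{-1/2}\sin k\xi$ of $H$ and the coordinates $x_m=\langle x,f_m\rangle$. Under $\mu$ they are independent standard Gaussians. The \emph{index} $m$ has \emph{frequency} $k_m=\lceil m/2\rceil$, and the Fourier coefficients of $x$ are $\hat x_k=(x_{2k-1}-\ii x_{2k})/\sqrt2$. The space $H_N$ is spanned by the frequencies up to $N$, and $\Pi_N$ is the projection on it. We set $F_N=\Pi_NF\circ\Pi_N$ and $\Lambda=\nu A^\theta$. Smooth functions, distributions and Sobolev spaces on $\TT$ are denoted by $\cS$, $\cS'$ and $H^s$.

A \emph{polynomial} depends on finitely many coordinates. We write $\partial_m$ for the derivative in $x_m$ and $\partial_vh=v\cdot\nabla h$ for the derivative along a vector field $v$. We also set
$$
\delta_m=\partial_m-x_m,\qquad \dv v=\sum_m\delta_mv_m,\qquad \cN=-\sum_m\delta_m\partial_m,\qquad \cL_0=\nu\sum_mk_m^{2\theta}\delta_m\partial_m .
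$$
Thus $\dv$ is the Gaussian divergence, and $\cN$ equals $n$ on the $n$-th Wiener chaos.

The norm of $L^r(\mu)$ or $L^r(\mathbb P)$ is $\|\cdot\|_r$, always with $r\ge 2$. For a polynomial $h$ of degree $d$ with values in a Hilbert space, hypercontractivity~\cite{Ja} gives $\|h\|_r+\|\nabla h\|_r\le C_{r,d}\|h\|_2$, whatever the number of variables. We use this without further mention. The symbol $\lesssim$ denotes an inequality up to a constant.

\section{Controlled solutions}\label{sec:controlled}

The following is the definition of~\cite{GJ}, with the reversed drift normalized to vanish at time zero as in~\cite{GP1}.

\begin{definition}
A stationary process $(u_t)_{t\ge0}$ with continuous paths in $\cS'$ is a \emph{controlled process} if the following conditions hold.
\begin{itemize}
\item[i)] Each $u_t$ has law $\mu$.
\item[ii)] There is a continuous $\cS'$-valued process $\cA$, with $\cA_0=0$, such that for every $\varphi\in\cS$ the process $\cA(\varphi)$ has zero quadratic variation and
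\begin{equation}\label{eq:decomposition}
M_t(\varphi)=u_t(\varphi)-u_0(\varphi)+\int_0^tu_s(\Lambda\varphi)\,\dd s-\cA_t(\varphi)
\end{equation}
is a martingale in the filtration of $u$, with quadratic variation $2t\langle\varphi,\Lambda\varphi\rangle$.
\item[iii)] For every $T$, the pair $(u_{T-t},\cA_{T-t}-\cA_T)_{t\le T}$ satisfies ii) in the backward filtration of $u$.
\end{itemize}
It is a \emph{controlled solution} if in addition, for every $T$ and every Schwartz function $\rho$ on $\RR$ with integral one, almost surely
\begin{equation}\label{eq:solution}
\cA=\lambda\lim_{\eps\to0}\int_0^\cdot F(\rho^\eps*u_s)\,\dd s\quad\text{in }C([0,T],H^{-3}),\qquad\rho^\eps=\eps^{-1}\rho(\cdot/\eps).
\end{equation}
\end{definition}

For $\nu>0$ and $\theta>1/2$ the time integral of $F$ is defined along every controlled process~\cite[Lemma~1]{GJ}. For $\theta\le1/2$ the existence of the limit in~\eqref{eq:solution} is part of what we have to prove.

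We will need the non-linearity in coordinates. For smooth $x$ and $k\ge1$,
$$
\widehat{F(x)}_k=\frac{\ii k}{\sqrt{2\pi}}\Big(\sum_{0<q<k}\hat x_q\hat x_{k-q}+2\sum_{q\ge1}\overline{\hat x_q}\,\hat x_{q+k}\Big).
$$
Put $\zeta_{2k-1,q}=\sqrt2\,\ii\,\overline{\hat x_q}\hat x_{q+k}$, $\zeta_{2k,q}=\ii\zeta_{2k-1,q}$ and $\beta_{l,q}=\re\zeta_{l,q}$. Then
\begin{equation}\label{eq:F}
\lambda\langle F(x),f_l\rangle=F^0_l(x)+g_l\sum_{q\ge1}\beta_{l,q}(x),\qquad g_l=\lambda k_l\sqrt{2/\pi},
\end{equation}
where $F^0_l$ is a sum of $O(k_l)$ quadratic monomials with coefficients $O(k_l)$. If $l^*$ is the other index with the same frequency as $l$, then $\im\zeta_{l,q}=\pm\beta_{l^*,q}$. The real and imaginary parts of $\zeta_{l,q}$ are orthonormal elements of the second chaos.

\section{Divergence free drifts and the It\^o trick}\label{sec:drifts}

A \emph{stream matrix} on $H_N$ is an antisymmetric matrix $\sB=(\sB_{lm})_{l,m\le2N}$ of real polynomials on $H_N$. It generates the vector field $B_l=\sum_m\delta_m\sB_{lm}$. Since the $\delta_m$ commute, $\dv B=0$. Conversely, a polynomial vector field with $\dv B=0$ is generated by
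\begin{equation}\label{eq:stream}
\sB_{lm}=(2+\cN)^{-1}(\partial_lB_m-\partial_mB_l).
\end{equation}
Indeed $\sum_m\delta_m(\partial_lB_m-\partial_mB_l)=(1+\cN)B_l$ and $\delta_m(2+\cN)^{-1}=(1+\cN)^{-1}\delta_m$.

From now on we fix $u_0$ with law $\mu$ and an independent $W$, and we put $M=\sqrt{2\Lambda}\,W$. For a divergence free polynomial vector field $B$ on $H_N$, let $X^B$ solve
\begin{equation}\label{eq:sde}
\dd X_t=\big(-\Lambda X_t+B(\Pi_NX_t)\big)\dd t+\dd M_t,\qquad X_0=u_0 .
\end{equation}

\begin{lemma}\label{lem:ito}
Equation~\eqref{eq:sde} has a unique global strong solution. It is stationary with marginal $\mu$, and its time reversal has the law of $X^{-B}$. For every polynomial $\Phi$ and all $s<t$,
\begin{equation}\label{eq:ito}
\Big\|\int_s^t\partial_B\Phi(X_{s'})\,\dd s'\Big\|_r\le2\|\Phi\|_r+C_r(t-s)^{1/2}\|\Lambda^{1/2}\nabla\Phi\|_r,
\end{equation}
where $C_r$ depends only on $r$.
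\end{lemma}

\begin{proof}
The frequencies above $N$ form an independent Ornstein--Uhlenbeck process, so we work on $H_N$. Take a smooth compactly supported $\chi$ equal to one on the unit ball, and let $B^{(n)}$ be generated by $\chi(\cdot/n)\sB$. This vector field is smooth, compactly supported and divergence free. The corresponding diffusion therefore preserves $\mu$, and its time reversal has generator $\cL_0-\partial_{B^{(n)}}$.

The norms $\|B^{(n)}\|_r$ are bounded in $n$. By stationarity and the equation, so are the norms $\|\sup_{t\le T}|X^{B^{(n)}}_t|\|_r$. Since $X^{B^{(n)}}$ and $X^B$ agree until they leave the ball of radius $n$, the first assertions follow as $n\to\infty$.

Now write the It\^o formula for $\Phi$ forward and backward on $[s,t]$ and subtract. The terms $\cL_0\Phi$ cancel, and we get
$$
\int_s^t\partial_B\Phi(X_{s'})\,\dd s'=\Phi(X_t)-\Phi(X_s)-\tfrac12(M^+-M^-).
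$$
Here $M^\pm$ are increments of a forward and a backward martingale, both with bracket $2\int_s^t|\Lambda^{1/2}\nabla\Phi|^2(X_{s'})\dd s'$. The Burkholder--Davis--Gundy inequality gives~\eqref{eq:ito}.
\end{proof}

To the Burgers drift we associate the infinite antisymmetric matrix
$$
\sF_{lm}(x)=\tfrac23\lambda\,\langle x,f_mf_l'-f_lf_m'\rangle .
$$
Each entry is a linear form in the frequencies $k_m+k_l$ and $|k_m-k_l|$, with coefficients $O(k_m+k_l)$.

\begin{lemma}\label{lem:burgers}
Let $k=k_l$, $K\ge2k$ and $G^K_l=\sum_{m\le2K}\delta_m\sF_{lm}$. Then
\begin{equation}\label{eq:G}
G^K_l=F^0_l+g_l\sum_{q\le K-k}\beta_{l,q}+D^K_l,
\end{equation}
where $D^K_l$ is a combination, with coefficients $O(K)$, of the $4k$ products $x_mx_{m'}$ such that $k_m\le K<k_{m'}=k_m+k$.
\end{lemma}

\begin{proof}
The Galerkin drift $\lambda F_K$ preserves the norm and the Lebesgue measure of $H_K$, so it is divergence free. Its stream matrix~\eqref{eq:stream} is $(\sF_{lm}\circ\Pi_K)_{l,m\le2K}$. By~\eqref{eq:F} this accounts for the first two terms in~\eqref{eq:G}. The difference $\sF_{lm}-\sF_{lm}\circ\Pi_K$ vanishes unless $k_m+k>K$. In that case it involves only the frequency $k_m+k$, and $\delta_m$ multiplies it by $-x_m$.
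\end{proof}

\section{Estimates on an oscillating drift}\label{sec:estimates}

In Sections~\ref{sec:estimates}--\ref{sec:existence} we assume $\theta\le1/2$. The data of this section are a stream matrix $\sB$ on $H_N$, two real polynomial vector fields $v,w$ on $H_N$, an index $l$ with frequency $k$, and a number $\sigma\in(0,1]$. We show that the drift $\bar V$ generated by
$$
\bar\sV_{mm'}=\sigma(w_mv_{m'}-v_mw_{m'})
$$
can be removed from $B$ and reproduced by a coupling to high frequencies.

Take integers $L\ge8$ and $Q\ge N$, and let
$$
\cJ=\{j:Q<j\le LQ\},\qquad\kappa=\frac1\sigma\sum_{j\in\cJ}\frac1j,\qquad\Delta_j=\kappa j,\qquad\sigma_\cI=\sum_{j\in\cI}\frac1{\Delta_j}\quad(\cI\subset\cJ).
$$
Then $\sigma_\cJ=\sigma$ and $1\le\frac12\log L\le\kappa\le\sigma^{-1}\log L$. The pairs of frequencies $\{2kj,2kj+k\}$, $j\in\cJ$, are disjoint. We call them \emph{tuned} and write
$$
\zeta_j=\zeta_{l,2kj}=\beta_j+\ii\beta_j'.
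$$
Under $\mu$ the $\zeta_j$ are independent of each other and of $\Pi_Nx$, and their law is invariant under rotations of the complex plane.

Let $K'=2kLQ+k$ and $N'=2K'$. For $N<q\le N'$ put $\Omega_q=q^{50}$, except that
$$
\Omega_{2kj+k}=(2kj)^{50}+\Delta_j,\qquad j\in\cJ .
$$
Let $R$ be the linear vector field which acts by $\hat x_q\mapsto\ii\Omega_q\hat x_q$ for $N<q\le N'$ and vanishes on $H_N$. It satisfies $\partial_R\zeta_j=\ii\Delta_j\zeta_j$. The only non-zero entries of its stream matrix above the diagonal are $\sR_{2q-1,2q}=-\Omega_q$.

The coupling is the vector field
$$
V=\sum_{j\in\cJ}\Big(\beta_jv+\beta_j'w+\tfrac12(\dv v)\nabla\beta_j+\tfrac12(\dv w)\nabla\beta_j'\Big).
$$
Since $\dv\nabla\zeta_j=-2\zeta_j$, it is generated by the stream matrix whose only non-zero entries above the diagonal are
$$
\sV_{mm'}=-\tfrac12\sum_{j\in\cJ}(v_m\partial_{m'}\beta_j+w_m\partial_{m'}\beta_j'),\qquad m\le2N<m'.
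$$
We define on $H_{N'}$ the stream matrix and the drift
\begin{equation}\label{eq:new}
\sB'=\sB-\bar\sV+\sV+\sR,\qquad B'=B-\bar V+V+R,
\end{equation}
and we write $X=X^B$ and $X'=X^{B'}$.

For a real polynomial $P$ on $H_N$ and an interval $\cI\subset\cJ$, let
\begin{equation}\label{eq:h}
h^P_\cI=\sum_{j\in\cI}P\zeta_j-\sigma_\cI\dv\big(P(\ii v-w)\big),\qquad I^P_\cI(t)=\int_0^th^P_\cI(X_s')\,\dd s .
\end{equation}
In this section $c_r$ depends only on $r$. The constants $C$ may depend on $r$, $P$ and the data, and $C_L$ may also depend on $L$. None of them depends on $Q$ or $\cI$.

\begin{lemma}\label{lem:main}
If $\tau=|t-s|\le1$, then
$$
\|I^P_\cI(t)-I^P_\cI(s)\|_r\le c_r\|P\|_r\,\sigma_\cI^{1/2}\min(\tau,Q^{-1})^{1/2}+\tau^{1/2}\Big(C\frac{\sigma_\cI^{1/2}}{(\log L)^{1/2}}+C_LQ^{-1/4}\Big).
$$
\end{lemma}

\begin{proof}
Since $h^P_\cI$ is additive in $\cI$, we may assume that $\tau\Delta_j\le1$ on all of $\cI$ or that $\tau\Delta_j>1$ on all of $\cI$.

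In the first case $\tau\le1/Q$ and $\tau|\cI|\le\sigma_\cI$. By stationarity the left hand side is at most
$$
\tau\|h^P_\cI\|_r\le c_r\tau\|P\|_r|\cI|^{1/2}+C\tau,
$$
which is enough.

In the second case $Q^{-1}\le C_L\tau$. We introduce the corrector
$$
\Phi=P\sum_{j\in\cI}\frac{\zeta_j}{\ii\Delta_j},\qquad\text{so that}\qquad\partial_R\Phi=\sum_{j\in\cI}P\zeta_j .
$$
On $\cI$ we have $\Delta_j^{-1}\le\min(\tau,Q^{-1})$. Moreover $\Lambda\le Cj$ on the $j$-th tuned pair, because $\theta\le1/2$. Hence
\begin{equation}\label{eq:Phi}
\|\Phi\|_r\le c_r\|P\|_r\,\sigma_\cI^{1/2}\min(\tau,Q^{-1})^{1/2},\qquad\|\Lambda^{1/2}\nabla\Phi\|_r^2\le C\sum_{j\in\cI}\frac j{\Delta_j^2}\le\frac{C\sigma_\cI}{\log L}.
\end{equation}
Since $\sum_j\Delta_j^{-2}\le1/Q$, we also have $\|\partial_{B-\bar V}\Phi\|_r\le CQ^{-1/2}$.

Next we compute
$$
\partial_V\Phi=\sum_{j\in\cI}\sum_{j'\in\cJ}\frac{\zeta_j}{\ii\Delta_j}\big(\beta_{j'}\partial_vP+\beta_{j'}'\partial_wP\big)+\frac P2\sum_{j\in\cI}\frac{\nabla\zeta_j}{\ii\Delta_j}\cdot\big((\dv v)\nabla\beta_j+(\dv w)\nabla\beta_j'\big).
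$$
Consider first the terms with $j'=j$, together with the last sum. The means of $\zeta_j\beta_j$, $\zeta_j\beta_j'$, $\nabla\zeta_j\cdot\nabla\beta_j$ and $\nabla\zeta_j\cdot\nabla\beta_j'$ are $1$, $\ii$, $2$ and $2\ii$. So the conditional mean of these terms given $\Pi_Nx$ is
$$
-\ii\sigma_\cI\big(\partial_{v+\ii w}P+P\dv(v+\ii w)\big)=-\sigma_\cI\dv\big(P(\ii v-w)\big).
$$
By conditional independence in $j$, they differ from this mean by at most $CQ^{-1/2}$ in $L^r$.

The terms with $j'\ne j$ are
$$
\frac1{\ii\Delta_j}\big(P_+\zeta_j\zeta_{j'}+P_-\zeta_j\overline{\zeta_{j'}}\big),\qquad P_\pm=\tfrac12\partial_{v\mp\ii w}P .
$$
Distinct products $\zeta_j\zeta_{j'}$, $\zeta_j\overline{\zeta_{j'}}$ are orthogonal, and each occurs at most twice. The sum over $0<|j-j'|\le Q^{1/2}$ therefore has norm at most $C(Q^{1/2}\sum_j\Delta_j^{-2})^{1/2}\le CQ^{-1/4}$. The sum of the remaining terms equals $\partial_R\Psi$, where
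$$
\Psi=-\sum_{\substack{j\in\cI,\ j'\in\cJ\\|j-j'|>Q^{1/2}}}\frac1{\Delta_j}\Big(\frac{P_+\zeta_j\zeta_{j'}}{\Delta_j+\Delta_{j'}}+\frac{P_-\zeta_j\overline{\zeta_{j'}}}{\Delta_j-\Delta_{j'}}\Big).
$$
Both inner denominators have modulus at least $|j-j'|$, so $\|\Psi\|_2\le CQ^{-3/4}$. The degree of $\Psi$ is bounded, $\|V\|_{2r}\le C_LQ^{1/2}$, and $\Lambda\le C_LQ$ on $H_{N'}$. Consequently
\begin{equation}\label{eq:Psi}
\|\Psi\|_r\le C_L\tau^{1/2}Q^{-1/4},\qquad\|\Lambda^{1/2}\nabla\Psi\|_r+\|\partial_{B-\bar V+V}\Psi\|_r\le C_LQ^{-1/4}.
\end{equation}

We now substitute $R=B'-(B-\bar V+V)$ in $\partial_R\Phi$ and in $\partial_R\Psi$. This gives
$$
\|h^P_\cI-\partial_{B'}(\Phi-\Psi)\|_r\le C_LQ^{-1/4}.
$$
The claim follows from Lemma~\ref{lem:ito}, applied to $B'$ and $\Phi-\Psi$, and from~\eqref{eq:Phi} and~\eqref{eq:Psi}.
\end{proof}

For a process $Y$ with $Y_0=0$ we set
$$
|Y|_{1/2}=\sup_{0<\tau\le1}\tau^{-1/2}\|Y_\tau\|_2 .
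$$
We write $o(1)$ for a quantity which vanishes when first $Q\to\infty$ and then $L\to\infty$.

\begin{corollary}\label{cor:step}
For all $T$, all $r$ and every real polynomial $P$ on $H_N$,
$$
\Big\|\max_\cI\sup_{t\le T}|I^P_\cI(t)|\Big\|_r=o(1),\qquad\Big\|\sup_{t\le T}|P(X_t')-P(X_t)|\Big\|_r=o(1).
$$
Moreover, for $m\le2N$,
$$
\Big|\int_0^\cdot\big(B_m'(X_s')-B_m(X_s)\big)\dd s\Big|_{1/2}\le c_2\sigma^{1/2}\big(\|v_m\|_2+\|w_m\|_2\big)+o(1).
$$
\end{corollary}

\begin{proof}
A non-empty $\cI$ satisfies $Q^{-1}\le C_L\sigma_\cI$, so the bound of Lemma~\ref{lem:main} is at most $o(1)(\tau\sigma_\cI)^{1/8}$. Regard $I^P_{(Q,j]}(t)$ as a function of the two parameters $(t,\sigma_{(Q,j]})$, interpolated linearly in the second. Kolmogorov's criterion with $r>16$ gives the first claim.

Since $\bar V_m=\sigma\dv(w_mv-v_mw)$, for $m\le2N$ we have
\begin{equation}\label{eq:error}
\int_0^t(B_m'-B_m)(X_s')\,\dd s=\re I^{v_m}_\cJ(t)+\im I^{w_m}_\cJ(t).
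\end{equation}
Thus $\Pi_NX'$ solves the same equation as $\Pi_NX$, with the same noise, up to an additive error whose supremum on $[0,T]$ is $o(1)$ in $L^r$. As $B$ is locally Lipschitz, Gronwall's lemma gives $\sup_{t\le T}|\Pi_N(X_t'-X_t)|\to0$ in probability.

Both processes have marginal $\mu$, so uniform integrability yields $\sup_{t\le T}\|h(X_t')-h(X_t)\|_r=o(1)$ for every polynomial $h$ on $H_N$. Inserting this in the equation shows that $\sup_{t\le T}|\Pi_N(X_t'-X_t)|\to0$ in every $L^r$. This implies the second claim. The last claim follows from the case $h=B_m$, from~\eqref{eq:error} and from Lemma~\ref{lem:main}.
\end{proof}

\section{The approximations}\label{sec:approx}

Fix a divergence free polynomial vector field $b$ on $H_{K_0}$, with $K_0\ge2$, and numbers $T_0\ge1$ and $\eta\in(0,1]$. We define stream matrices $\sB^n$ on $H_{N_n}$, where $N_n=2K_n$. The first one, $\sB^0$, is a stream matrix of $b$ extended by zero.

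Step $n\ge0$ leads from $\sB^n$ to $\sB^{n+1}$ and \emph{visits} one row. The rows are visited in rounds,
$$
1;\quad1,2;\quad1,2,3;\quad\dots
$$
Suppose that step $n$ belongs to round $p$ and visits row $l$. Define the vector field $a$ and the data of Sec.~\ref{sec:estimates} by
\begin{equation}\label{eq:data}
a_m=(\sB^n_{lm}-\sF_{lm})\,\mathbf 1_{l<m\le2K_n},\qquad\sigma=p^{-4},\qquad v=g_lf_l,\qquad w=-\frac a{g_l\sigma}.
\end{equation}
We apply~\eqref{eq:new} with $N=N_n$ and $\sB=\sB^n$, and set $\sB^{n+1}=\sB'$ and $K_{n+1}=K'$. Since $K_n\ge2^{n+1}$, we have $l\le p\le n+1\le K_n/2$. In particular $a$ is indeed a polynomial vector field on $H_{N_n}$.

With this choice $\bar\sV_{lm}=a_m$, and $\bar\sV$ vanishes outside row and column $l$. So the step replaces the entries $(l,m)$ with $l<m\le2K_n$ by those of $\sF$. It also \emph{creates} the frequencies in $(N_n,N_{n+1}]$. We denote by $\cQ_n=\{2k_lj:j\in\cJ\}$ the set of lower frequencies of its tuned pairs, and we write
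$$
X^n=X^{B^n},\qquad\cA^n_t=\int_0^tB^n(X^n_s)\,\dd s .
$$

It remains to choose $L$ and $Q$ at step $n$. Let $\|Y\|_{(n)}=\|\sup_{t\le T_0+n}|Y_t|\|_{n+2}$. Let $\mathcal M_n$ be the set of monomials of degree at most $n$ in $x_1,\dots,x_n$, including $1$. Let $\mathcal P_n$ be the finite set of polynomials on $H_{N_n}$ consisting of
\begin{itemize}
\item the coordinates $x_m$ and the products $PB^n_m$, for $m\le2N_n$ and $P\in\mathcal M_n$;
\item if $n\ge1$, the elements of $\mathcal P_{n-1}$ and the polynomials $h^P_\cI$ of step $n-1$ with $P\in\mathcal M_{n-1}$.
\end{itemize}
We take $L$, and then $Q$, so large that:
\begin{itemize}
\item[(A)] $\|h(X^{n+1})-h(X^n)\|_{(n)}\le\eta2^{-n-1}N_n^{-10}$ for $h\in\mathcal P_n$;
\item[(B)] $\|\max_\cI|I^P_\cI|\|_{(n)}\le2^{-n}$ for $P\in\mathcal M_n$;
\item[(C)] $|(\cA^{n+1}-\cA^n)(f_m)|_{1/2}\le c_2\sigma^{1/2}(\|v_m\|_2+\|w_m\|_2)+2^{-n}$ for $m\le2N_n$;
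\item[(D)] $\kappa\le Q$, and $\|V_{m'}\|_{n+2}+\max_m\|\sV_{mm'}\|_2\le m'$ for $m'>2N_n$.
\end{itemize}
Corollary~\ref{cor:step} gives (A)--(C). The norms in (D) are bounded uniformly in $L$ and $Q$, and they vanish unless $m'>Q$. So (D) can be achieved too.

By (A), each coordinate of $X^n$ converges locally uniformly in time, almost surely and in every $L^r$. We call the limit $u$. It satisfies
\begin{equation}\label{eq:close}
\|h(u)-h(X^n)\|_{(n)}\le\eta2^{-n}N_n^{-10},\qquad h\in\mathcal P_n .
\end{equation}
From here on, constants may depend on the whole sequence $(\sB^n)$, on a time horizon $T$, on $r$ and on a fixed monomial $P$. They do not depend on the step, the index or the frequency under consideration. In particular, finitely many steps can always be absorbed in a constant.

\begin{lemma}\label{lem:rows}
The construction has the following properties.
\begin{itemize}
\item[i)] If step $n$ visits a row which was last visited at step $n'<n$, then $a_m=0$ for $m\le2K_{n'}$.
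\item[ii)] For each $m$ there are at most $m$ steps with $a_m\ne0$. At these steps $p\le m$ and $\|a_m\|_2\lesssim m^{50}$.
\item[iii)] If step $n$ visits row $l$, then
$$
\dv a=B^n_l-G^{K_n}_l,\qquad B^{n+1}_l=G^{K_n}_l+g_l\sum_{q\in\cQ_n}\beta_{l,q}.
$$
The $l$-th component of the drift then stays the same until the next visit to row $l$.
\end{itemize}
\end{lemma}

\begin{proof}
An entry $(l,m)$ with $l<m$ receives its first value in $\sB^0$ or when the frequency $k_m$ is created. By (D) this value has norm $\lesssim m^{50}$. The entry is changed only once, to $\sF_{lm}$, at the first visit to row $l$ with $m\le2K_n$. This proves i) and ii), except for the bound on $p$. At a first visit $m>l=p$, and at a later visit $m>2K_{n'}\ge4(p-1)\ge p$.

Row $l$ is first visited in round $l$, after the rows $1,\dots,l-1$. From then on all entries $(m,l)$ with $m<l$ agree with $\sF$. The columns $m>2K_n$ of $\sB^n$ contain only entries of $\sR$, and none of these lies in row $l$. This gives the formula for $\dv a$. The formula for $B^{n+1}_l$ follows because $\bar V_l=\dv a$ and $w_l=0$. At any later step which visits another row we have $v_l=w_l=0$, so row $l$ is not affected.
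\end{proof}

For a frequency $q$ with $N_{n-1}<q\le N_n$, put $Y_q(t)=e^{-\ii\Omega_qt}\widehat{(X^n_t)}_q$. By~\eqref{eq:sde}, (D) and~\eqref{eq:close}, for $|t-s|\le1$,
\begin{equation}\label{eq:Y}
\|Y_q(t)-Y_q(s)\|_r\lesssim\min(1,q|t-s|^{1/2}),\qquad\Big\|\sup_{t\le T}\big|\widehat{(u_t)}_q-e^{\ii\Omega_qt}Y_q(t)\big|\Big\|_r\lesssim q^{-10}.
\end{equation}

\begin{lemma}\label{lem:controlled}
The limit $u$ has continuous paths in $H^s$ for every $s<-1/2$. It is stationary with marginal $\mu$ and satisfies~\eqref{eq:decomposition} with $M=\sqrt{2\Lambda}\,W$, where $\cA$ is the coordinatewise limit of $\cA^n$. For every $\varphi\in\cS$ we have $|\cA(\varphi)|_{1/2}<\infty$, and $\cA(\varphi)$ has zero quadratic variation.
\end{lemma}

\begin{proof}
For any $\gamma\in(0,1)$, the first bound in~\eqref{eq:Y} is at most $q^\gamma|t-s|^{\gamma/2}$. Kolmogorov's criterion and the second bound then give $\|\sup_{t\le T}|\widehat{(u_t)}_q|\|_2\lesssim_\gamma q^\gamma$. This proves the continuity.

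The marginals, the stationarity and the equation pass to the limit. In particular $\cA$ has stationary increments and continuous paths in $\cS'$, and
\begin{equation}\label{eq:Abound}
\Big\|\sup_{t\le T}|\cA_t(f_l)|\Big\|_2\lesssim k_l .
\end{equation}

Fix $m$ and let $n_m$ be the first $n$ with $m\le2N_n$. We write
\begin{equation}\label{eq:telescope}
\cA(f_m)=\cA^{n_m}(f_m)+\sum_{n\ge n_m}(\cA^{n+1}-\cA^n)(f_m).
\end{equation}
The first term has seminorm $|\cdot|_{1/2}$ at most $\|B^{n_m}_m\|_2\lesssim m^{50}$. For the others we use (C). The visits to row $m$ contribute at most $c_2|g_m|\sum_pp^{-2}\lesssim m$ through $v_m$. By Lemma~\ref{lem:rows}~ii), at most $m$ steps contribute through $w_m$, each by $c_2p^2\|a_m\|_2/|g_l|\lesssim m^{52}$. So the seminorms of the terms in~\eqref{eq:telescope} have sum $\lesssim m^{53}$.

For smooth $\varphi$, the process $\cA(\varphi)$ is therefore a double series, over $m$ and $n$, which converges absolutely for $|\cdot|_{1/2}$. At time $\tau$ each of its terms is $O(\tau)$ in $L^2$. Dominated convergence gives $\tau^{-1}\EE|\cA_\tau(\varphi)|^2\to0$ as $\tau\to0$. Since the increments are stationary, the quadratic variation vanishes.
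\end{proof}

\section{Existence of strong solutions}\label{sec:existence}

We now identify $\cA$ with the Burgers drift. To obtain the It\^o formula at the same time, we fix $T$ and a monomial $P$, and we measure a polynomial $h$ by
$$
\|h\|_*=\Big\|\sup_{t\le T}\Big|\int_0^t(Ph)(u_s)\,\dd s\Big|\Big\|_2 .
$$

\begin{lemma}\label{lem:fast}
Let $q=k_m$ and $q'=k_{m'}$. If $q<q'\le2q$ and the pair $\{q,q'\}$ is not tuned at any step, then $\|x_mx_{m'}\|_*\lesssim q^{-4}$.
\end{lemma}

\begin{proof}
We may assume that $q$ is large. By (D) we have $\Omega_q=\tilde q^{50}+O(q^2)$, where $\tilde q\in[q/2,q]$ is the lower frequency of the tuned pair containing $q$, and $\tilde q=q$ if there is no such pair. Our assumption means that $\tilde q\ne\tilde q'$. Hence $|\Omega_{q'}\pm\Omega_q|\gtrsim q^{49}$.

By~\eqref{eq:Y}, up to an error $O(q^{-10})$ it suffices to bound $\int_0^te^{\ii\phi s}Z_s\dd s$. Here $\phi=\Omega_{q'}\pm\Omega_q$, and $Z$ is $P(u)Y_{q'}Y_q$ or $P(u)Y_{q'}\overline{Y_q}$.

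By Lemma~\ref{lem:controlled}, each coordinate of $u$ is $1/2$-H\"older in time with values in $L^2$. Interpolating with its bounded $L^{18}$ norm, we find that it is $1/8$-H\"older with values in $L^6$. Together with~\eqref{eq:Y} and H\"older's inequality, this gives $\|Z_t-Z_s\|_2\lesssim q|t-s|^{1/8}$.

A time shift by $\tau=\pi/|\phi|$ changes the sign of the exponential. Thus, for $t\le T$,
$$
\Big|\int_0^te^{\ii\phi s}Z_s\,\dd s\Big|\le\frac12\int_0^T|Z_{s+\tau}-Z_s|\,\dd s+\tau^{1/2}\Big(\int_0^{T+1}|Z_s|^2\dd s\Big)^{1/2}.
$$
The $L^2$ norm of the right hand side is $\lesssim q^{1-49/8}\le q^{-4}$.
\end{proof}

\begin{lemma}\label{lem:series}
For every $l$ the processes
$$
\Sigma^P_{l,J}(t)=\int_0^t\Big[P\Big(F^0_l+g_l\sum_{q\le J}\beta_{l,q}\Big)\Big](u_s)\,\dd s
$$
converge in $C([0,T])$ as $J\to\infty$, almost surely and in $L^2$. Their limit is also the $L^2$ limit of $\int_0^\cdot(PB^n_l)(X^n_s)\dd s$ as $n\to\infty$. For $P=1$ this limit is $\cA(f_l)$, and
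\begin{equation}\label{eq:max}
\Big\|\sup_J\sup_{t\le T}|\Sigma^1_{l,J}(t)|\Big\|_2\lesssim k_l^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $k=k_l$. Call $q$ \emph{free} if $\{q,q+k\}$ is not tuned. We use Lemma~\ref{lem:fast} for $q\ge k$ and stationarity for $q<k$. This gives
\begin{equation}\label{eq:free}
\sum_{q\text{ free}}\|g_l\beta_{l,q}\|_*\lesssim k^2,\qquad\|D^{K_n}_l\|_*\lesssim K_n^{-2}\quad\text{if }K_n\ge2k .
\end{equation}
For the second bound, note that no tuned pair has one frequency at most $K_n$ and the other above $K_n$.

Every $q$ which is not free belongs to a set $\cQ_n$ such that step $n$ visits $l$ or $l^*$. These sets lie in disjoint intervals. For such a step put
$$
U_n=\Big\|\max_\cI\sup_{t\le T}\Big|g_l\sum_{j\in\cI}\int_0^t(P\beta_{l,2kj})(u_s)\,\dd s\Big|\Big\|_2 .
$$
There are at most $N_{n+1}^2$ intervals $\cI$ at step $n$. So (B) and~\eqref{eq:close} imply
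\begin{equation}\label{eq:block}
\Big\|\max_\cI\sup_{t\le T}\Big|\int_0^th^P_\cI(u_s)\,\dd s\Big|\Big\|_2\lesssim2^{-n}.
\end{equation}

Suppose that step $n$ visits $l^*$. Then $\beta_{l,2kj}=\pm\beta_j'$, and we use
$$
\im h^P_\cI=\sum_{j\in\cI}P\beta_j'-\sigma_\cI g_l\,\delta_{l^*}P .
$$
By~\eqref{eq:block} we get $U_n\lesssim k^2p^{-4}+k2^{-n}$. There is at most one such step in each round, so
\begin{equation}\label{eq:partner}
\sum_{n\text{ visits }l^*}U_n\lesssim k^2 .
\end{equation}

Suppose now that step $n$ visits $l$. By~\eqref{eq:data},
\begin{equation}\label{eq:real}
g_l\re h^P_\cI=g_l\sum_{j\in\cI}P\beta_j-\frac{\sigma_\cI}\sigma\dv(Pa).
\end{equation}
Call the visit \emph{late} if it is not the first one and $\partial_aP=0$. By Lemma~\ref{lem:rows}~i), all but finitely many visits are late. At a late visit $\dv(Pa)=P\dv a$, and therefore $U_n\le\|\dv a\|_*+Ck2^{-n}$. If $n'$ is the previous visit, Lemmas~\ref{lem:burgers} and~\ref{lem:rows}~iii) give
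$$
\dv a=D^{K_{n'}}_l-D^{K_n}_l-g_l\sum_{\substack{K_{n'}<q+k\le K_n\\q\notin\cQ_{n'}}}\beta_{l,q}.
$$
The last sum runs over free values of $q$ and over entire sets $\cQ_{n''}$ coming from visits to $l^*$. Its ranges are disjoint for different visits. Hence~\eqref{eq:free} and~\eqref{eq:partner} give
\begin{equation}\label{eq:late}
\sum_{n\text{ late}}U_n\lesssim k^2 .
\end{equation}
The bounds~\eqref{eq:free}, \eqref{eq:partner} and~\eqref{eq:late} imply the convergence of $\Sigma^P_{l,J}$.

To identify the limit, let $n'$ be the last visit to row $l$ before step $n$. By Lemmas~\ref{lem:burgers} and~\ref{lem:rows}~iii), the process $\int_0^\cdot(PB^n_l)(u_s)\dd s$ differs from $\Sigma^P_{l,K_{n'}-k}$ by at most $\|D^{K_{n'}}_l\|_*+U_{n'}$ in norm. This tends to zero. By~\eqref{eq:close} we may replace $u$ by $X^n$ in the integral.

Finally let $P=1$. Then only the first visit to $l$, say step $n$, is not late. The sum of the whole series is $\cA(f_l)$, which satisfies~\eqref{eq:Abound}. The terms outside $\cQ_n$, including $F^0_l$, contribute $O(k^2)$. Therefore $\|g_l\sum_{q\in\cQ_n}\beta_{l,q}\|_*\lesssim k^2$. Using~\eqref{eq:block} and~\eqref{eq:real} with $\cI=\cJ$, we obtain $\|\dv a\|_*\lesssim k^2$. Using them again with general $\cI$, we obtain $U_n\lesssim k^2$. This proves~\eqref{eq:max}.
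\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{th:existence}
Let $\theta\le1/2$, $\nu\ge0$ and $\lambda\neq0$. Let $u_0$ be a white noise and $W$ an independent cylindrical Brownian motion. Let $b$ be a divergence free polynomial vector field on some $H_K$, and let $T_0,\eta>0$. Then~\eqref{eq:sbe} has a controlled solution $(u_t)_{t\ge0}$, with initial value $u_0$, martingale part $M=\sqrt{2\nu}A^{\theta/2}W$ and continuous paths in $H^s$ for all $s<-1/2$, which has the following properties.
\begin{itemize}
\item[i)] It is strong and Markov. More precisely, there are measurable maps $S_t$ such that, for all $s,t\ge0$, almost surely
$$
u_{s+t}=S_t\big(u_s,(W_{s+s'}-W_s)_{s'\le t}\big).
$$
\item[ii)] For every polynomial $\Phi$ and every $\rho$ as in~\eqref{eq:solution}, almost surely
\begin{multline*}
\Phi(u_t)=\Phi(u_0)+\int_0^t\langle\nabla\Phi(u_s),\dd M_s\rangle\\
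+\lim_{\eps\to0}\int_0^t\Big(\cL_0\Phi(u_s)+\lambda\langle F(\rho^\eps*u_s),\nabla\Phi(u_s)\rangle\Big)\dd s,
\end{multline*}
where the limit is locally uniform in $t$.
\item[iii)] $\|\sup_{t\le T_0}|\Pi_K(u_t-X^b_t)|\|_2\le\eta$.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume $K\ge2$, $T_0\ge1$ and $\eta\le1$. Let $u$ be the process of Sec.~\ref{sec:approx}, with $K_0=K$. Property iii) follows from~\eqref{eq:close} with $n=0$.

Let $k=k_l$ and $c^\eps_q=\overline{\hat\rho(\eps q)}\hat\rho(\eps(q+k))$, where the Fourier transform is normalized by $\hat\rho(0)=1$. By~\eqref{eq:F},
$$
\lambda\langle F(\rho^\eps*x),f_l\rangle=F^0_l(\rho^\eps*x)+g_l\sum_{q\ge1}\re\big(c^\eps_q\zeta_{l,q}(x)\big).
$$
The weights $c^\eps_q$ tend to $1$ as $\eps\to0$. They are bounded and of bounded variation in $q$, uniformly in $\eps$ and $k$. We sum by parts and apply Lemma~\ref{lem:series} to $l$ and $l^*$. For every monomial $P$, this shows that
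$$
\lambda\int_0^\cdot P(u_s)\langle F(\rho^\eps*u_s),f_l\rangle\,\dd s\longrightarrow\lim_{J\to\infty}\Sigma^P_{l,J}\quad\text{in }C([0,T]),\text{ almost surely}.
$$
For $P=1$ the limit is $\cA(f_l)$. By~\eqref{eq:max}, the left hand side is then bounded, uniformly in $\eps$ and $t\le T$, by a random variable $\Gamma_l$ with $\|\Gamma_l\|_2\lesssim k_l^2$. Since $\sum_lk_l^{-6}\Gamma_l^2<\infty$ almost surely, \eqref{eq:solution} follows by dominated convergence.

For ii), write the It\^o formula for $\Phi(X^n)$, expand each $\partial_l\Phi$ in monomials, and let $n\to\infty$. The terms containing $B^n$ converge by Lemma~\ref{lem:series}, and we have just identified their limit. The other terms involve only finitely many coordinates.

By~\eqref{eq:solution}, the increments of $\cA$ on a time interval are functions of $u$ on that interval. So $M$ is adapted to the filtration of $u$. It is a martingale in this filtration because $u$ is adapted to $(u_0,W)$.

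In the same way, the process $\check M$ defined by~\eqref{eq:decomposition} for the reversed pair is adapted to the backward filtration. It is the coordinatewise limit of the corresponding processes $\check M^n$ for $X^n$. By Lemma~\ref{lem:ito}, $\check M^n$ is a Brownian motion with covariance $2\Lambda$, and its increments after time $t$ are independent of $(X^n_{T-s})_{s\le t}$. Both properties pass to the limit. Together with Lemma~\ref{lem:controlled}, this shows that $u$ is a controlled solution.

It remains to prove i). We use the topology of coordinatewise convergence. Write $X^n_t=S^n_t(u_0,W)$ and $u_t=S_t(u_0,W)$. These maps depend on $W$ only through its restriction to $[0,t]$, and $S^n_t\to S_t$ in measure. Let $W^s=W_{s+\cdot}-W_s$. Uniqueness for~\eqref{eq:sde} gives $X^n_{s+t}=S^n_t(X^n_s,W^s)$.

All the pairs $(X^n_s,W^s)$ and $(u_s,W^s)$ have the law of $(u_0,W)$. Hence $S^n_t(X^n_s,W^s)-S_t(X^n_s,W^s)\to0$ in probability. For the same reason, Lusin's theorem and $X^n_s\to u_s$ give $S_t(X^n_s,W^s)\to S_t(u_s,W^s)$ in probability. This proves the identity in i), which implies the Markov property.
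\end{proof}

\section{Non-uniqueness for $\theta\le1/2$}\label{sec:nonuniq}

Let $O$ denote the Ornstein--Uhlenbeck process, that is, the solution of~\eqref{eq:sde} with $B=0$. We say that a sequence of controlled solutions $u^n$, with initial value $u_0$ and martingale part $M$, \emph{converges to} $O$ if $\|\sup_{t\le1}|\Pi_K(u^n_t-O_t)|\|_2\to0$ for every $K$.

\begin{theorem}\label{th:threshold}
Let $\nu>0$ and $\lambda\ne0$.
\begin{itemize}
\item[i)] If $\theta\le1/2$, there are infinitely many probabilistically strong, Markov controlled solutions with the same $u_0$ and $W$ and with pairwise different laws.
\item[ii)] There is a sequence of controlled solutions converging to $O$ if and only if $\theta\le1/2$.
\end{itemize}
\end{theorem}

\begin{proof}
For $c\in\RR$, let $b$ be the rotation $\hat x_1\mapsto\ii c\hat x_1$ of $H_1$. Then
$$
\EE\Big[\widehat{(X^b_1)}_1\overline{\widehat{(X^b_0)}_1}\Big]=e^{-\nu+\ii c}.
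$$
Theorem~\ref{th:existence} gives solutions for which the same correlation is arbitrarily close to this number. This proves i). Taking $b=0$ on $H_n$ and $\eta=1/n$ proves one implication in ii).

Now let $\theta>1/2$ and suppose that $u^n$ converges to $O$. By~\cite[Lemma~5]{GJ}, every controlled solution satisfies
$$
\Big\|\cA_1(f_1)-\lambda\int_0^1\langle F_N(u_s),f_1\rangle\,\dd s\Big\|_2\le CN^{1/2-\theta},
$$
with $C$ independent of $N$ and of the solution. Along the sequence, $\cA_1(f_1)\to0$ in $L^2$ by~\eqref{eq:decomposition}. In the limit we get
$$
\Big\|g_1\sum_{q<N}\int_0^1\beta_{1,q}(O_s)\,\dd s\Big\|_2\le CN^{1/2-\theta}.
$$
The terms of the sum are orthogonal and the first one is not zero. This is a contradiction for large $N$.
\end{proof}

\section{The inviscid equation}\label{sec:inviscid}

Only upper bounds on the dissipation were used to prove Theorem~\ref{th:existence}. When $\nu=0$, equation~\eqref{eq:sde} is an ordinary differential equation and the maps $S_t$ do not depend on $W$. Theorem~\ref{th:existence} and the proof of Theorem~\ref{th:threshold}~i) then give the following statement.

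\begin{corollary}
There are infinitely many families $(S_t)_{t\ge0}$ of measurable maps preserving the white noise $\mu$ with the following properties. For all $s,t\ge0$ we have $S_0=\mathrm{id}$ and $S_{s+t}=S_t\circ S_s$, $\mu$-almost everywhere. For each $\rho$ as in~\eqref{eq:solution} and $\mu$-almost every $x$, the path $t\mapsto S_tx$ is continuous in $H^s$ for all $s<-1/2$ and solves the inviscid Burgers equation
$$
S_tx=x+\lim_{\eps\to0}\int_0^t\partial_\xi\big((\rho^\eps*S_sx)^2\big)\,\dd s
$$
in $H^{-3}$, locally uniformly in time.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{AS} A.~Agrachev and A.~Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. \textbf{7} (2005).

\bibitem{DS} C.~De~Lellis and L.~Sz\'ekelyhidi, \emph{The Euler equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009).

\bibitem{GT} M.~Gerencs\'er and F.~Toninelli, \emph{Weak coupling limit of KPZ with rougher than white noise}, arXiv preprint (2024).

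\bibitem{GoJ} P.~Gon\c calves and M.~Jara, \emph{Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch. Ration. Mech. Anal. \textbf{212} (2014).

\bibitem{Gr} L.~Gr\"afner, \emph{The infinitesimal generator of the KPZ fixed point}, arXiv:2612.39570.

\bibitem{GPP} L.~Gr\"afner, N.~Perkowski and S.~Popat, \emph{Energy solutions of singular SPDEs on Hilbert spaces with applications to domains with boundary conditions}, arXiv:2411.07680.

\bibitem{GJ} M.~Gubinelli and M.~Jara, \emph{Regularization by noise and stochastic Burgers equations}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{1} (2013); arXiv:1208.6551.

\bibitem{GP1} M.~Gubinelli and N.~Perkowski, \emph{Energy solutions of KPZ are unique}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{GP2} M.~Gubinelli and N.~Perkowski, \emph{The infinitesimal generator of the stochastic Burgers equation}, Probab. Theory Related Fields \textbf{178} (2020).

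\bibitem{Ha} M.~Hairer, \emph{Renormalisation in the presence of variance blowup}, arXiv preprint (2024).

\bibitem{HZZ} M.~Hofmanov\'a, R.~Zhu and X.~Zhu, \emph{A class of supercritical/critical singular stochastic PDEs: existence, non-uniqueness, non-Gaussianity, non-unique ergodicity}, arXiv:2205.13378.

\bibitem{Ja} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{PSV} G.~Papanicolaou, D.~Stroock and S.~R.~S.~Varadhan, \emph{Martingale approach to some limit theorems}, Duke Univ. Math. Ser. III, 1977.

\bibitem{SL} H.~Sussmann and W.~Liu, \emph{Limits of highly oscillatory controls and the approximation of general paths by admissible trajectories}, Proc. 30th IEEE Conference on Decision and Control, 1991.

\end{thebibliography}

\end{document}
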